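\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\lambda}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\tL}{\tilde\Lambda}
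\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}

\title{The momentum amplituhedron is a positive geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The momentum amplituhedron describes the tree amplitudes of $\mathcal N=4$ super Yang--Mills theory in spinor-helicity variables. Damgaard, Ferro, {\L}ukowski and Parisi conjectured that it is a positive geometry. We prove this for any number of particles, any helicity, and generic Mandelstam-positive external data. The main new ingredient is that the kinematic varieties of Grassmannian forests have rational singularities, which allows us to assemble the canonical form from its residues.
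\end{abstract}

\section{Introduction}

The \emph{momentum amplituhedron} $\cM_{n,k}$ of Damgaard, Ferro, {\L}ukowski and Parisi \cite{DFLP} is a semi-algebraic set of dimension $2n-4$ in a product of two Grassmannians. It was designed to encode the $n$-particle $\mathrm N^{k-2}\mathrm{MHV}$ tree amplitude of $\mathcal N=4$ super Yang--Mills theory. It is the spinor-helicity counterpart of the $m=4$ amplituhedron \cite{AT}. Such sets are linked to amplitudes by the notion of a \emph{positive geometry} \cite{ABL}: a semi-algebraic set with a unique rational top form whose residues are, recursively, the forms of its boundary components. The set $\cM_{n,k}$ depends on external data $(\Lambda,\tL)$. The central conjecture of \cite[Section 2]{DFLP} is that it is a positive geometry when these data make the planar Mandelstam variables positive. See \cite[Section 4.2.10]{Maz} for a recent account.

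\medskip

We prove this conjecture for all $n$ and $k$ and generic data. The proof rests on the following criterion. A \emph{boundary system} is, roughly, a family of oriented semi-algebraic sets that is closed under taking boundary components and in which every boundary has multiplicity one, see Definition \ref{def:system}.

\begin{mainthm}\label{thm:A}
Let $\cS$ be a boundary system. Suppose that for every $(V,T)\in\cS$ the variety $V$ is unirational and has rational singularities. Then every member of $\cS$ is a positive geometry.
\end{mainthm}

The use of unirationality and rational singularities for this purpose is due to Koefler, Pavlov and Sinn \cite{KPS}. They combine these properties with the mixed Hodge theory of Brown and Dupont \cite{BD}, and need those intersections of boundary divisors which are not faces to miss the semi-algebraic set. Theorem \ref{thm:A} makes no assumption on such intersections. This matters here, because all Mandelstam divisors pass through every vertex of $\cM_{n,k}$. The proof glues residues, as in polar homology \cite{KR} and in the theory of plane polypols \cite{Polypols}.

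For the amplituhedron in momentum twistor space, the positive geometry property was proved for $k=m=2$ in \cite{RST}, and for $m=2$ and generic data in \cite{KPS}. In the physical case $m=4$, it is known that the BCFW cells form a tiling \cite{ELT} and that the amplituhedron is a ball \cite{LamBall}. The closest earlier results on the momentum amplituhedron are the following.
\begin{itemize}
\item For $k=2$ and $k=n-2$ it is a copy of $\Gr_{\ge0}(2,n)$, and its form is computed in \cite{DFLP}. For general $k$ a candidate form is defined there as a sum over BCFW cells.
\item Ferro, {\L}ukowski and Moerman \cite{FLM} proposed a list of its faces. Moerman and Williams \cite{MW} restated this conjectural list in terms of Grassmannian forests and enumerated it.
\item Galashin \cite{Gal} proved that Mandelstam-positive data exist and that the BCFW cells tile $\cM_{n,k}$. We use his tiling theorem in the form of Theorem \ref{thm:galashin}.
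\end{itemize}

The faces of the $m=2$ amplituhedron are sections of positroid varieties \cite{LamFaces}, whose singularities are well understood. The faces of $\cM_{n,k}$ are sections of different varieties, on which several intermediate momenta become massless. We prove that these have rational singularities (Theorem \ref{thm:rational}). As in \cite{LamFaces,KPS}, a transversality theorem then transfers this to generic sections. We also have to determine the real boundary of each face. Here one new feature is that several faces can lie on the same kinematic variety. The outcome is our main result, whose terms are explained in Section \ref{sec:prelim}.

\begin{mainthm}\label{thm:B}
Let $2\le k\le n-2$ and let $(\Lambda,\tL)$ be generic Mandelstam-positive data. Then $(X_{\Lambda,\tL},\cM_{n,k}(\Lambda,\tL))$ is a positive geometry. Its canonical form has poles only where a planar Mandelstam variable vanishes.
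\end{mainthm}

Section \ref{sec:prelim} contains definitions and quoted results. In Section \ref{sec:criterion} we prove Theorem \ref{thm:A} and a formula for the canonical form in terms of tilings. Section \ref{sec:kinematic} treats the kinematic varieties and Section \ref{sec:faces} the faces of $\cM_{n,k}$. Theorem \ref{thm:B} is proved in Section \ref{sec:last}.

\section{Preliminaries}\label{sec:prelim}

We first recall positive geometries, then the momentum amplituhedron, and finally some facts on rational singularities.

Let $V$ be an irreducible normal real projective variety of dimension $d$. A \emph{region} in $V$ is a non-empty semi-algebraic set $T\subset V(\R)$ which is the closure of its interior, and whose interior lies in the smooth locus and is oriented. The \emph{algebraic boundary} of $T$ is the Zariski closure of $\partial T$. For an irreducible component $W$ of it, let $T_W$ be the closure of the interior of $W\cap\partial T$ in $W(\R)$. The pairs $(W,T_W)$ are the \emph{boundary components} of $(V,T)$.

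\begin{definition}[Positive geometries \cite{ABL}]
If $d=0$, then $(V,T)$ is a positive geometry with canonical form $\pm1$, according to the orientation. If $d>0$, it is a \emph{positive geometry} if the following hold.
\begin{enumerate}
\item Every boundary component, with the induced orientation, is a positive geometry of dimension $d-1$.
\item There is a unique non-zero rational $d$-form on $V$, the \emph{canonical form}, which has simple poles along the boundary components, has their canonical forms as its residues, and has no other poles.
\end{enumerate}
\end{definition}

We write $\Gr_{\ge0}(h,d)$ and $\Gr_{>0}(h,d)$ for the sets of $h$-planes in $\R^d$ whose Pl\"ucker coordinates $\Delta_I$ are non-negative, respectively positive. Vectors in such a plane are extended periodically by $u_{i+d}=(-1)^{h-1}u_i$. The resulting \emph{twisted shift} of coordinates preserves both sets. Put $\alt(u)=(u_1,-u_2,u_3,\dots)$. The map $D\mapsto D^\vee:=\alt(D^\perp)$ preserves non-negativity and positivity.

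Let $\var(u)$ be the number of sign changes of $u$, ignoring zeros, with $\var(0)=-1$. We use the theorem of Gantmacher and Krein, see \cite{Karp}. If $D\in\Gr_{\ge0}(h,d)$, then $\var(u)\le h-1$ for all $u\in D$. If $D\in\Gr_{>0}(h,d)$, then $\var(w)\ge h$ for all non-zero $w\in D^\perp$. We call $u\in D$ \emph{full} if $\var(u)\ge h-2$.

For $J\subset[d]$ let $\kappa_D(J)$ be the rank of the bilinear form $\sum_{j\in J}u_jw_j$ on $D\times D^\perp$. It equals the connectivity $\rk(J)+\rk(J^c)-h$ in the matroid of $D$. A \emph{channel} is a cyclic interval $J\subset[d]$ with $2\le|J|\le d-2$.

\begin{definition}[Momentum amplituhedron \cite{DFLP}]
Let $2\le k\le n-2$. \emph{Positive data} are subspaces $\Lambda,\tL\subset\R^n$ with $\Lambda^\perp\in\Gr_{>0}(k-2,n)$ and $\tL\in\Gr_{>0}(k+2,n)$. Put
\[
\Fl=\{(\la,\tl)\in\Gr(2,n)^2:\la\perp\tl\},\qquad X=X_{\Lambda,\tL}=\{(\la,\tl)\in\Fl:\la\subset\Lambda_\CC,\ \tl\subset\tL_\CC\}.
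\]
The \emph{momentum amplituhedron} $\cM=\cM_{n,k}(\Lambda,\tL)$ is the image of
\[
\Phi:\Gr_{\ge0}(k,n)\to X(\R),\qquad C\mapsto(C\cap\Lambda,\ C^\perp\cap\tL).
\]
\end{definition}

Replacing $(C,\Lambda,\tL)$ by $(C^\vee,\alt\tL,\alt\Lambda)$ exchanges the roles of $\la$ and $\tl$. We call this symmetry \emph{parity}. If $\Phi(C)=(\la,\tl)$, then all non-zero vectors of $\la$ are full in $C$, and all non-zero vectors of $\alt\tl$ are full in $C^\vee$.

By appending rapidly increasing rows, extend $\Lambda^\perp$ to some $E\in\Gr_{>0}(k,n)$. The Cauchy--Binet formula gives $C\cap E^\perp=0$, so $C\cap\Lambda$ is a two-dimensional complement of $E^\perp$ in $\Lambda$. With parity, this shows that $\Phi$ is a rational map which is regular on $\Gr_{\ge0}(k,n)$, and that $\cM$ lies in a product of affine charts of $\Gr(2,\Lambda)$ and $\Gr(2,\tL)$. On these charts we represent $\la$ and $\tl$ by $2\times n$ matrices depending regularly on the point. Their columns $\la_i,\tl_i$ are called \emph{spinors}. Put
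\[
\langle ij\rangle=\det(\la_i,\la_j),\quad [ij]=\det(\tl_i,\tl_j),\quad p_I=\sum_{i\in I}\la_i\tl_i^T,\quad s_I=\det p_I=\sum_{i<j\in I}\langle ij\rangle[ij].
\]
The $s_I$ for channels $I$ are the \emph{planar Mandelstam variables}. The brackets $\langle12\rangle$ and $[12]$ do not vanish on $\Phi(\Gr_{>0}(k,n))$, see \cite{DFLP} or Lemma \ref{lem:winding}. We orient the bases so that both are positive there.

\begin{definition}[Mandelstam-positive and generic data]
Positive data are \emph{Mandelstam-positive} if $s_I\ge0$ on $\cM$ for all channels $I$. Let $r\ge4$ be the rank of the pairing between $\Lambda$ and $\tL$. The pairs of subspaces with given $r$ form one orbit $\cE_r$ of the action $(\Lambda,\tL)\mapsto(g\Lambda,g^{-T}\tL)$ of $\GL_n$. A statement holds for \emph{generic} data if, for every $r$, it holds outside a proper Zariski closed subset of $\cE_r$.
\end{definition}

For the largest $r$ this is genericity in the usual sense. For $r=4$ we have $\Lambda^\perp\subset\tL$. If these two spaces are spanned by the first rows of a totally positive matrix, then the data are Mandelstam-positive by \cite[Theorem 1.12 and the discussion following it]{Gal}. Such data form a non-empty open subset of $\cE_4(\R)$, so Theorem \ref{thm:B} is never vacuous.

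\begin{definition}[Positive kinematics]
Let $2\le h\le d-2$. Let $\la,\tl$ be real $2\times d$ matrices with $\la\tl^T=0$, both extended periodically with the sign $(-1)^{h-1}$. The pair is \emph{$h$-positive} if, after a change of bases,
\begin{enumerate}
\item $\langle i\,i{+}1\rangle>0$ and $[i\,i{+}1]>0$ for all $i$, and $s_J>0$ for all channels $J$;
\item the sequence $\la_1,\dots,\la_{d+1}$ turns by the total angle $(h-1)\pi$, and $\tl_1,\dots,\tl_{d+1}$ by $(h+1)\pi$.
\end{enumerate}
\end{definition}

\begin{theorem}[Galashin \cite{Gal}]\label{thm:galashin}
For every $h$-positive pair there is $D\in\Gr_{\ge0}(h,d)$ with $\la\subset D$ and $\tl\subset D^\perp$.
\end{theorem}

Indeed, the $h$-positive pairs form the ambient momentum amplituhedron of \cite{Gal}. Its BCFW tiling provides such a $D$ for a dense set of pairs, and $\Gr_{\ge0}(h,d)$ is compact.

\medskip

Varieties with rational singularities are normal and Cohen--Macaulay. We need five further facts about them, all over $\CC$.
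\begin{itemize}
\item[(R1)] If $V$ is projective and unirational with rational singularities, then $H^i(V,\cO_V)=0$ for $i>0$. Indeed, these groups can be computed on a resolution, which has no holomorphic forms of positive degree.
\item[(R2)] For a flat morphism, the set of points at which the fibre has rational singularities is open. If the base and all fibres have rational singularities, so does the total space \cite{Elkik}.
\item[(R3)] Affine quotients by reductive groups preserve rational singularities \cite{Boutot}.
\item[(R4)] Let $a\le a'$, $b\le b'$ and $a+b\le m$. The variety of pairs $(A,B)\in\Mat_{a'\times m}\times\Mat_{b'\times m}$ with $AB^T=0$, $\rk A\le a$ and $\rk B\le b$ is irreducible and has rational singularities \cite{Kempf}. It is the birational image of a vector bundle over the variety of mutually orthogonal subspaces of dimensions $a$ and $b$.
\item[(R5)] If two subvarieties of a flag variety have rational singularities, so does the intersection of one with a general translate of the other \cite[Theorem 2.5]{BCMP}.
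\end{itemize}

In bases adapted to the pairing, the matrices representing points of $X$ form an open subset of the product of an affine space with the variety in (R4) for $a=a'=b=b'=2$ and $m=r$. So $X$ is irreducible of dimension $2n-4$ and has rational singularities. Its four equations have independent differentials wherever $\la\cap\tL^\perp=0$. By the theorem of Gantmacher and Krein this holds on $\cM$. Hence $X(\R)$ is a smooth orientable manifold near $\cM$.

\section{A cohomological criterion for positive geometries}\label{sec:criterion}

In this section we prove Theorem \ref{thm:A} and explain how to compute the resulting forms.

\subsection{Gluing residues}

A region $T$ defines a semi-algebraic chain $[T]$. We fix compatible sign conventions for boundaries of chains, residues and Poincar\'e duality.

\begin{definition}[Boundary systems]\label{def:system}
A \emph{boundary system} is a finite set $\cS$ of pairs $(V,T)$, with $T$ a region in $V$ and all $V$ inside one projective variety, with the following property. If $\dim V>0$, then the algebraic boundary of $T$ is non-empty and of pure codimension one, each boundary component $(W,T_W)$ with a suitable orientation belongs to $\cS$, and
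\[
\partial[T]=\sum_W[T_W].
\]
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For an irreducible subvariety $V$ let $\cC(V)$ be the group of chains generated by the $[T]$ with $(V,T)\in\cS$. It is zero if $V$ does not occur in $\cS$. The boundary map has components $\partial_W:\cC(V)\to\cC(W)$, indexed by the prime divisors $W\subset V$. Since $\partial^2=0$, for each $Z\subset V$ of codimension two we have
\begin{equation}\label{eq:dd}
\sum_{Z\subset W\subset V}\partial_Z\partial_W=0.
\end{equation}
By induction on $d=\dim V$ we construct homomorphisms $\Omega_V$ from $\cC(V)$ to the rational $d$-forms with at most simple poles, such that
\begin{equation}\label{eq:res}
\Res_W\Omega_V(\sigma)=\Omega_W(\partial_W\sigma)\quad\text{for all prime divisors }W\subset V.
\end{equation}
For $d=0$ take the multiplicity of the point. Let $d>0$ and let $V$ occur in $\cS$. By (R1) and Serre duality,
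\[
H^0(V,\omega_V)=0,\qquad\text{and}\qquad H^1(V,\omega_V)=0\ \text{ if }d\ge2.
\]
As $V$ is normal, a form without poles in codimension one is a section of $\omega_V$. So \eqref{eq:res} has at most one solution, and additivity follows once existence is known.

Fix $\sigma$ and put $\eta_W=\Omega_W(\partial_W\sigma)$. If $d=1$, then $V\cong\PP^1$ and the numbers $\eta_W$ sum to zero, so they are the residues of a form with simple poles. Let $d\ge2$, and let $D$ be the union of the prime divisors of $V$ that occur in $\cS$. There is an exact sequence
\[
0\to\omega_V\to\omega_V(D)\xrightarrow{\ \Res\ }\omega_D\to0,
\]
where $\omega_D=\mathcal Ext^1(\cO_D,\omega_V)$ is the dualizing sheaf of $D$. As $H^1(V,\omega_V)=0$, it suffices to show that $\eta=(\eta_W)$ is a section of $\omega_D$.

The sheaf $\omega_D$ satisfies $S_2$, so this can be tested at the generic point of each prime divisor $Z\subset D$. Choose functions $x_1,\dots,x_{d-2}$ restricting to a transcendence basis of $\CC(Z)$. Then $\cO_{D,Z}$ is a local ring of a reduced curve over $\CC(x_1,\dots,x_{d-2})$. Each $W\supset Z$ is normal and contributes one smooth branch. By Rosenlicht's description of the dualizing sheaf of a curve \cite[Section 5.2]{Conrad}, it suffices to check that $\sum_W\Res_Z(f\eta_W)=0$ for all $f\in\cO_{D,Z}$. The poles are simple, so by induction this sum equals
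\[
f|_Z\cdot\Omega_Z\Big(\sum_W\partial_Z\partial_W\sigma\Big),
\]
which vanishes by \eqref{eq:dd}. This completes the construction.

Now let $(V,T)\in\cS$ with $d>0$. By induction its boundary components are positive geometries with non-zero canonical forms $\Omega_W([T_W])$. By \eqref{eq:res}, the form $\Omega_V([T])$ has these residues and no other poles. It is non-zero because there is at least one boundary component, and we have seen that it is unique.
\end{proof}

\subsection{Canonical forms from tilings}

The next proof uses the description of canonical forms by Poincar\'e duality from \cite{BD}.

\begin{proposition}\label{prop:tiling}
In the setting of Theorem \ref{thm:A}, let $(V,T)\in\cS$ have dimension $d$. Let $\psi_\alpha:(\CC^*)^d\dashrightarrow V$ be finitely many real birational maps which are regular and injective on $\R^d_{>0}$. Suppose that the sets $\psi_\alpha(\R^d_{>0})$ are disjoint, lie in the interior of $T$, and have dense union in $T$. Let $\epsilon_\alpha=\pm1$ record whether $\psi_\alpha$ preserves the orientation. Then the canonical form of $(V,T)$ is, up to a global sign,
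\[
\sum_\alpha\epsilon_\alpha\,(\psi_\alpha)_*(\dlog t_1\wedge\dots\wedge\dlog t_d).
\]
\end{proposition}

\begin{proof}
Let $\sigma$ be a semi-algebraic $d$-chain in $V(\R)$ and $\omega$ an integral combination of forms $\dlog f_1\wedge\dots\wedge\dlog f_d$. Call them \emph{dual} if, on some smooth dense open set $U\subset V$ missing $\partial\sigma$, the Borel--Moore class of $\sigma$ is Poincar\'e dual to $(2\pi i)^{-d}[\omega]$. This relation survives shrinking $U$, so it is additive and birationally invariant. The suitably oriented positive orthant is dual to $\dlog t_1\wedge\dots\wedge\dlog t_d$. Hence $\pm[T]$ is dual to the displayed sum.

We show by induction on $d$ that $\omega=\Omega_V(\sigma)$ whenever $\sigma\in\cC(V)$ is dual to $\omega$. This is clear for $d=0$. Along a prime divisor $W$, the form $\omega$ has at most a simple pole, and its residue is again a combination of dlog forms. The boundary map in Borel--Moore homology is Poincar\'e dual to $2\pi i$ times the residue map, so $\partial_W\sigma$ is dual to $\Res_W\omega$. If $W$ occurs in $\cS$, then $\Res_W\omega=\Omega_W(\partial_W\sigma)$ by induction. Otherwise $\partial_W\sigma=0$, and then $\Res_W\omega=0$ because logarithmic forms inject into cohomology \cite[Section 3.2]{Deligne}. Thus $\omega$ solves \eqref{eq:res}.
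\end{proof}

\section{Kinematic varieties of Grassmannian forests}\label{sec:kinematic}

This section is independent of the external data. We attach a variety to each Grassmannian forest and show that it has rational singularities.

\subsection{Forests and spinor configurations}

\begin{definition}[Grassmannian forests, cf.\ \cite{Postnikov,MW}]
A \emph{Grassmannian forest} $F$ is a forest drawn in a disk, with $n$ \emph{legs} joining its vertices to the boundary points $1,\dots,n$. Edges between two vertices are \emph{internal}, and legs also count as edges. A vertex $v$ of degree $d_v$ carries a \emph{helicity} $h_v$ with $1\le h_v\le d_v-1$. The only exception is a \emph{lollipop}, a vertex whose only edge is a leg, for which $h_v\in\{0,1\}$. We call $(h_v,d_v)$ the type of $v$. We require $\sum_vh_v-e(F)=k$, where $e(F)$ is the number of internal edges.

A vertex other than a lollipop is \emph{white} if $h_v=1$, \emph{black} if $h_v=d_v-1$, and \emph{grey} otherwise. The \emph{shape} of $F$ is obtained by forgetting the helicities of the grey vertices.
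\end{definition}

Parity exchanges white and black. Put
\[
W_{h,d}=\{(\la,\tl)\in\Mat_{2\times d}^2:\ \la\tl^T=0,\ \rk\la\le h,\ \rk\tl\le d-h\}.
\]
Its dimension is $4d-4$ for grey types and $3d-1$ for all other types.

\begin{definition}[Kinematic varieties]
A \emph{configuration} on $F$ is a choice of $(\la^v,\tl^v)\in W_{h_v,d_v}$ for each vertex, with columns indexed by the edges at $v$, such that $\la^v_e=\la^w_e$ and $\tl^v_e=-\tl^w_e$ for each internal edge $e=vw$. It is \emph{regular} if all spinors are non-zero, except possibly at lollipops. Its \emph{boundary value} is the collection of spinors on the legs. The \emph{kinematic variety} $K_F\subset\Mat_{2\times n}^2$ is the Zariski closure of the set of boundary values of regular configurations.
\end{definition}

The variety $K_F$ depends only on the shape of $F$. It is stable under $\GL_2\times\GL_2$ and under the \emph{rescalings} $(\la_i,\tl_i)\mapsto(t\la_i,t^{-1}\tl_i)$.

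For a set $J$ of edges at $v$ put $p^v_J=\sum_{e\in J}\la_e^v(\tl^v_e)^T$ and $s^v_J=\det p^v_J$. Summing the equations at the other vertices gives $p^v_J=p_I$, where $I$ is the set of legs reached from $v$ through $J$. So these are polynomial functions on $K_F$. Adding whole components of $F$ to $I$ does not change $p_I$. If $J$ is a cyclic interval at $v$, planarity lets us enlarge $I$ in this way to a cyclic interval $\widehat J\subset[n]$.

In particular each edge has a momentum $p_e$, defined up to sign, of rank at most one on $K_F$. Non-zero matrices of rank one can locally be factored by regular functions, uniquely up to rescaling. This has two consequences. A regular configuration is determined by its boundary value $y$ up to rescalings on the internal edges. Moreover, every point of $K_F$ near $y$ comes from a nearby regular configuration, and the same holds over $\R$.

\subsection{Rational singularities}

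We isolate a standard argument from the theory of Schubert varieties.

\begin{lemma}\label{lem:P1}
Let $\GL_2$ act linearly on a vector space $E$, and let $Z\subset E$ be a closed subvariety with rational singularities which is stable under a Borel subgroup $B$. Suppose that $\pi:\GL_2\times^BZ\to E$ is birational onto a normal variety $K$. Then $K$ has rational singularities.
\end{lemma}

\begin{proof}
The source $Z'$ has rational singularities and is closed in $\PP^1\times E$. The fibres of $\operatorname{pr}:\PP^1\times E\to E$ are curves, so $R^1\pi_*\cO_{Z'}$ is a quotient of $R^1\operatorname{pr}_*\cO=0$, and the higher direct images vanish. By normality $\pi_*\cO_{Z'}=\cO_K$. Now compose $\pi$ with a resolution of $Z'$.
\end{proof}

\begin{theorem}\label{thm:rational}
For every Grassmannian forest $F$ the following hold.
\begin{enumerate}
\item $K_F$ is irreducible of dimension $\sum_v\dim W_{h_v,d_v}-5e(F)$ and has rational singularities.
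\item $K_F$ is smooth at the boundary value of a regular configuration with $\rk\la^v=\min(2,h_v)$ and $\rk\tl^v=\min(2,d_v-h_v)$ for all $v$ other than lollipops.
\item The smooth real points are dense in $K_F(\R)$ in the analytic topology.
\end{enumerate}
\end{theorem}

\begin{proof}
The variety $K_F$ is the product of the varieties of the components, so let $F$ be a tree, with arbitrary $n$ and $k$. A lollipop gives $\CC^2$. Any other single vertex gives $W_{h,d}$, to which (R4) applies. Its points of maximal ranks form one orbit of $\GL_2\times\GL_2\times\GL_d$, and all its real points lift to real points of the vector bundle in (R4). This proves the theorem for one vertex.

Otherwise choose a vertex $v$ with one internal edge $e$ and legs $1,\dots,m$. Remove $v$, so that $e$ becomes a leg of a tree $F'$, and put $K'=K_{F'}$. We show that the three properties pass from $K'$ to $K_F$. If $m=1$, then $K_F=K'$. By parity we may therefore assume that $v$ is white with $m\ge2$, or grey with $m\ge3$. Put $a=1$ in the first case and $a=2$ in the second, and consider
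\[
q:\Mat_{a\times m}\times\Mat_{2\times m}\to\Mat_{a\times2},\qquad(A,\tilde A)\mapsto A\tilde A^T.
\]
Let $Y\to K'$ be the pullback of $q$ along the map $\tl_e^T$ if $a=1$, and along $\la_e\tl_e^T$ if $a=2$. A point of $Y$ determines spinors on the new legs. The $\tl_i$ are the columns of $\tilde A$. The $\la_i$ are the columns of $\la_eA$ if $a=1$, and of $A$ if $a=2$.

\medskip\noindent\emph{Step 1: $Y$ is normal and irreducible.}
The map $q$ is a submersion where $A$ or $\tilde A$ has full rank. These points are dense in every fibre, over $\CC$ and over $\R$. Indeed, if $\rk\tilde A\le1$, then the vectors orthogonal to its rows form a space of dimension at least $m-1\ge a$. Adding to $A$ a small matrix of rank $a$ with rows in this space gives $A$ full rank. So all fibres are complete intersections of the expected dimension, $q$ is flat, and $Y$ is Cohen--Macaulay.

A general point of $K'$ maps to a matrix of rank one. If $a=1$, the fibre over it has no critical points. If $a=2$, its critical points satisfy $\rk A=\rk\tilde A=1$ and form a set of dimension $2m-1$, so of codimension $2m-3\ge3$. As $K'$ is normal, $Y$ is smooth in codimension one, hence normal. It is a cone for a positive grading, hence connected, and so it is irreducible.

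\medskip\noindent\emph{Step 2: $K_F$ is a quotient of $Y$.}
Let $\CC^*$ act with weight $1$ on $\la_e$ and weight $-1$ on $\tl_e$, and also with weight $-1$ on $A$ if $a=1$. We have $\la_e\tl_e^T=\sum_{i\le m}\la_i\tl_i^T$ on $Y$. Therefore the invariant ring is generated by the spinors on the legs of $F$. The regular configurations on $F$ map onto a dense subset of $Y$, so $K_F=Y/\!\!/\CC^*$. In particular $K_F$ is normal and irreducible.

Over $\{p_e\ne0\}$ the quotient map is a principal bundle, which gives the dimension. At a configuration as in (2) the matrix $A$ has full rank, because $\la_e$ lies in the span of $\la_1,\dots,\la_m$. This gives (2).

Every real point of $K_F$ lifts to $Y(\R)$. To see this, consider the real matrix of products of coordinates of weights $1$ and $-1$. If it is non-zero, rescale a lift so that these coordinates become real. If it is zero, take the lift fixed by $\CC^*$. Next, move a real point of $Y$ inside its fibre to a point where $q$ is a submersion, and then over a smooth real point of $K'$. This shows that smooth real points are dense in $Y(\R)$. Every real neighbourhood of such a point is Zariski dense in $Y$, and (3) follows.

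\medskip\noindent\emph{Step 3: rational singularities for $m\ge a+2$.}
The fibre $q^{-1}(0)$ is reduced by Step 1 and has rational singularities by (R4). By (R2) and homogeneity, so do all fibres. Then $Y$ has rational singularities by (R2), and $K_F$ by (R3).

\medskip\noindent\emph{Step 4: rational singularities for $m=a+1$.}
Now $q^{-1}(0)$ is reducible, and we use Lemma \ref{lem:P1} instead. Let $\GL_2$ act on the pair $(\la_1,\la_2)$ by linear combinations and on $(\tl_1,\tl_2)$ contragrediently. This fixes $p_1+p_2$ and preserves $K_F$. Let $B$ be the Borel subgroup which acts on $\la_2$ and on $\tl_1$ by scalars.

If $v$ is white and trivalent, let $Z\cong K'\times\CC^2$ be the image of $\{A=(1,0)\}\subset Y$. On $Z$ we have $\la_2=0$, the spinor $\tl_2$ is free, and leg $1$ plays the role of $e$. So $Z$ is a $B$-stable divisor in $K_F$. A general point of $K_F$ satisfies exactly one linear relation between $\la_1$ and $\la_2$. Hence $\GL_2\times^BZ\to K_F$ is birational.

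If $v$ is grey and $4$-valent, replace it by a black vertex with edges $e,1,f$ and a white vertex with edges $f,2,3$. Let $Z\subset K_F$ be the kinematic variety of the new tree. By the trivalent case, applied twice, $Z$ is a divisor with rational singularities. The group $B$ preserves the conditions $\langle23\rangle=0$ and $[e\,1]=0$. Under these conditions the matrix $p_2+p_3=\la_e\tl_e^T-p_1$ is a multiple of $\la_2\tl_1^T$, which provides the spinors on $f$. So $Z$ is $B$-stable. At a general point of $Z$, the spinors $\la_1,\la_2$ are independent and $\la_3\neq0$. At any such point exactly one line of combinations of $\la_1,\la_2$ is parallel to $\la_3$. So $\GL_2\times^BZ\to K_F$ is generically injective, and it is birational by dimension.

In both cases Lemma \ref{lem:P1} finishes the proof.
\end{proof}

The pairs of rank two in $K_F$ form a principal $\GL_2\times\GL_2$-bundle over a closed subvariety $P_F\subset\Fl$. It inherits irreducibility, rational singularities, and properties (2) and (3). Only finitely many varieties $P_F$ occur for given $n$.

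\section{Faces of the momentum amplituhedron}\label{sec:faces}

We now attach a subset of $\cM$ to each forest and determine its interior and boundary. From here on the data are generic and Mandelstam-positive. Moving the data in $\cE_r$ translates $X$ in the flag variety $\Fl$. So we may assume the following.
\begin{itemize}
\item[(G1)] All nearby data in $\cE_r(\R)$ are Mandelstam-positive. Indeed, the boundary of a semi-algebraic set is not Zariski dense.
\item[(G2)] Each $P_F\cap X$ has the expected dimension and rational singularities, and the intersection is transverse wherever both varieties are smooth. Moreover, $X$ meets properly the finitely many subvarieties specified in the proof of Proposition \ref{prop:facet}. This is Kleiman's theorem \cite{Kleiman} together with (R5).
\item[(G3)] Every point of $P_F\cap\cM$ is a limit of smooth real points of $P_F\cap X$. Indeed, by Sard's theorem the smooth locus of $X(\R)$ is transverse to a fixed semi-algebraic Whitney stratification of $P_F(\R)$. Transverse sections preserve the adjacency of strata, so this follows from Theorem \ref{thm:rational}(3).
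\end{itemize}

\subsection{Gluing and sign variation}

A \emph{tuple} on $F$ is a family $D=(D_v)$ with $D_v\in\Gr_{\ge0}(h_v,d_v)$, the coordinates being the edges at $v$ in cyclic order. Its amalgamation $C=\gl(D)\in\Gr_{\ge0}(k,n)$ is given by
\begin{equation}\label{eq:glue}
\Delta_I(C)=\prod_v\Delta_{I_v}(D_v),
\end{equation}
see \cite{Book,Postnikov}. Here $(I_v)$ is the family of $h_v$-subsets which contains exactly the legs in $I$ and contains each internal edge exactly once. In a forest there is at most one such family, and $\Delta_I=0$ if there is none. The point $\gl(D)$ is defined whenever some product is non-zero.

A tuple is \emph{proper} if no $D_v$ has a loop or coloop, except at lollipops. At white and black vertices this means that $D_v$ is totally positive. A proper tuple is \emph{strict} if $\kappa_{D_v}(J)\ge2$ for every channel $J$ at every grey vertex.

For a proper tuple, $C$ is built from the $D_v$ by twisted shifts, direct sums and $2$-sums
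\[
C_1\oplus_2C_2=\{(u,u'):(u,z)\in C_1\text{ and }(z,u')\in C_2\text{ for some }z\in\R\},
\]
and \eqref{eq:glue} is the Laplace expansion. So each $u\in C$ extends uniquely to vectors $u^v\in D_v$ which agree on internal edges. Each $w\in C^\perp$ extends uniquely to vectors $w^v\in D_v^\perp$ which are opposite on internal edges. Conversely, all such families give vectors of $C$ and $C^\perp$. These statements hold after sign changes of the coordinates at each vertex, which come from the shifts and depend only on $F$. We suppress these signs. The maps $C\to D_v$ and $C^\perp\to D_v^\perp$ are onto, so
\begin{equation}\label{eq:kappa}
\kappa_C(\widehat J)=\kappa_{D_v}(J).
\end{equation}
Extending the rows of $\Phi(C)$ gives a real configuration on $F$, the \emph{induced} configuration. Amalgamation commutes with parity.

\begin{lemma}\label{lem:full}
Let $D$ be proper. If $u\in\gl(D)$ is full, then every $u^v$ is full in $D_v$.
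\end{lemma}

\begin{proof}
In a non-negative $h$-plane with $h\le1$ every vector is full. For $h\ge2$, the number of sign changes per period of $u\ne0$ is the element of $\{\var u,\var u+1\}$ congruent to $h-1$ modulo $2$. So $u$ is full if and only if this number is $h-1$, and fullness is invariant under twisted shifts.

Let $C_1,C_2$ have dimensions $h_1,h_2$. In a direct sum,
\[
\var(u,u')\le\var u+\var u'+1\le\var u+h_2.
\]
In a $2$-sum, which has dimension $h_1+h_2-1$, we claim that $\var(u,u')\le\var(u,z)+h_2-1$. If $z\ne0$, this follows from $\var(u,u')\le\var(u,z)+\var(z,u')$. If $z=0$, then $u'$ lies in a non-negative $(h_2-1)$-plane, so $\var u'\le h_2-2$ and the claim follows again. For both sums, fullness of $(u,u')$ therefore implies fullness of its restriction to $C_1$, and likewise to $C_2$.
\end{proof}

\begin{lemma}\label{lem:winding}
Let $E\in\Gr_{\ge0}(h,d)$ with $h\ge2$. Let $\la$ be a $2\times d$ matrix such that every non-trivial combination of its rows is a full vector of $E$.
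\begin{enumerate}
\item If $i$ is not a loop of $E$, then $\la_i\ne0$.
\item If any two cyclically consecutive columns of $E$ are independent, then all $\langle i\,i{+}1\rangle$ are non-zero and have the same sign, and $\la_1,\dots,\la_{d+1}$ turns by $(h-1)\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a shift let $i=1$. Let $j$ be minimal such that columns $1$ and $j$ of $E$ are independent. The vectors of $E$ with $u_1=u_j=0$ vanish on $1,\dots,j$ and form a non-negative $(h-2)$-plane. None of them is full, so $\langle1j\rangle\ne0$. This proves (1) and the non-vanishing in (2).

Every non-trivial combination $u$ of the rows has exactly $h-1$ sign changes per period. Suppose that $\langle i{-}1\,i\rangle$ and $\langle i\,i{+}1\rangle$ have opposite signs. Then $u_j=\langle ij\rangle$ vanishes at $i$ and has equal signs at $i\pm1$. A small perturbation creates two more sign changes, a contradiction. So the $\la_i$ turn monotonically and cross a general line $h-1$ times per period.
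\end{proof}

\begin{lemma}\label{lem:mandelstam}
Let $C\in\Gr_{\ge0}(k,n)$ and let $I$ be a cyclic interval with $\kappa_C(I)\ge2$. Then $s_I(\Phi(C))>0$.
\end{lemma}

\begin{proof}
Regard $s_I$ as a function of the four rows $(u_1,u_2,w_1,w_2)\in C^2\times(C^\perp)^2$. It is multilinear, hence harmonic, and it is not identically zero since $\kappa_C(I)\ge2$. Move the data by $g\in\GL(C)\times\GL(C^\perp)$ near the identity. Then $\Phi(C)=(\la,\tl)$ becomes $(g\la,g^{-T}\tl)$, and the rows of these pairs fill a neighbourhood of the original rows. By (G1), $s_I\ge0$ on this neighbourhood. The minimum principle gives $s_I(\Phi(C))>0$.
\end{proof}

\subsection{Open faces}

Let $\Pi_F\subset\Gr_{\ge0}(k,n)$ be the closure of the set of amalgamations of totally positive tuples. Put
\[
\cM_F=\Phi(\Pi_F),\qquad\cM_F^\circ=\{\Phi(\gl D):D\text{ strict}\},
\]
and let $V_F$ be the Zariski closure of $\cM_F$. Totally positive tuples are strict, and they form a connected dense subset of the set of all tuples. So $\cM_F^\circ$ is connected and dense in $\cM_F$.

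\begin{lemma}\label{lem:strict}
The configuration induced by a strict tuple is regular. Consecutive columns of $\la^v$ are independent if $h_v\ge2$, and those of $\tl^v$ if $d_v-h_v\ge2$. At a grey vertex, $(\la^v,\tl^v)$ is $h_v$-positive.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:full} and strictness, Lemma \ref{lem:winding}(2) applies to $\la^v$ when $h_v\ge2$. By parity it applies to $\alt\tl^v$ when $d_v-h_v\ge2$. In that case $\alt\tl^v$ turns by $(d_v-h_v-1)\pi$, so $\tl^v$ turns by $(h_v+1)\pi$ in the opposite direction. At a grey vertex all $s_J^v$ are positive, by \eqref{eq:kappa} and Lemma \ref{lem:mandelstam}. Change bases to make the consecutive brackets positive. This multiplies all $s^v_J$ by one factor, which is positive as one sees from a channel with $|J|=2$. So the pair is $h_v$-positive.

At a white vertex the spinors $\la^v_e$ are non-zero multiples of each other. Starting from an edge $e$ not at a lollipop, walk through white vertices until you reach a leg or a vertex with $h_v\ge2$. Lemma \ref{lem:winding}(1), applied to $\gl(D)$ or to $D_v$, shows that $\la_e\ne0$. By parity $\tl_e\ne0$.
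\end{proof}

\begin{proposition}\label{prop:open}
The variety $V_F$ is a connected component of $P_F\cap X$. It is unirational and has rational singularities. The set $\cM_F^\circ$ is open in $V_F(\R)$ and lies in the smooth locus.
\end{proposition}

\begin{proof}
Let $y=\Phi(\gl D)$ with $D$ strict. By Lemma \ref{lem:strict}, Theorem \ref{thm:rational}(2) and (G2), $y$ is a smooth point of $P_F\cap X$. A nearby real point $y'$ comes from a real regular configuration $(\la^v,\tl^v)$ close to the induced one. We construct a strict tuple $D'$ with $\la^v\subset D'_v$ and $\tl^v\subset D_v'^\perp$.

At a white vertex let $D'_v$ be the row span of $\la^v$. At a black vertex let it be the orthogonal complement of the row span of $\tl^v$. These spaces are close to $D_v$, hence totally positive. At a grey vertex the pair is still $h_v$-positive, so Theorem \ref{thm:galashin} provides $D'_v$. It has no loops or coloops because the spinors are non-zero, and $\kappa_{D'_v}(J)\ge2$ because $s^v_J\ne0$.

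The two planes of $y'$ now lie in $\gl(D')$ and in its orthogonal complement. Since $y'\in X$, we get $y'=\Phi(\gl D')$. So $\cM_F^\circ$ is a connected open set of smooth real points of the normal scheme $P_F\cap X$, and its Zariski closure is a connected component. It has rational singularities by (G2). It is dominated by $\prod_v\Gr(h_v,d_v)$ via $\Phi\circ\gl$.
\end{proof}

\subsection{Facets}

An internal edge may be \emph{contracted} if it joins two white or two black vertices, or if it meets a bivalent vertex. Its endpoints merge to a vertex of type $(h_1+h_2-1,d_1+d_2-2)$. This does not change the set of amalgamations of strict tuples, so it does not change $\cM_F^\circ$ or $\cM_F$. A forest is called \emph{contracted} if it has no such edge.

\begin{definition}[Moves]
A \emph{move} turns a contracted forest $F$ into a forest $G$, not necessarily contracted, in one of the following ways.
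\begin{itemize}
\item[(S)] \emph{Splitting.} Replace a grey vertex of type $(h,d)$ by two adjacent vertices carrying the edges of a channel $J$ and of its complement. Their helicities sum to $h+1$, and each of them is grey or trivalent.
\item[(D)] \emph{Deletion.} Delete an internal edge between a white and a black vertex. Or detach a leg from a white (black) vertex and end it in a lollipop of helicity $0$ (respectively $1$). A white vertex keeps its helicity and a black vertex loses one. Here a bivalent vertex counts as white only.
\end{itemize}
\end{definition}

\begin{example}
For $n=6$ and $k=3$, the forest with one vertex has $15$ moves. They correspond to the equations $\langle i\,i{+}1\rangle=0$, $[i\,i{+}1]=0$ and $s_{\{i,i+1,i+2\}}=0$. For $n=8$ and $k=4$, the channel $\{1,2,3,4\}$ can be split with helicities $(2,3)$ or $(3,2)$. The two resulting forests have the same kinematic variety. This is why unions of faces appear in Section \ref{sec:last}.
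\end{example}

\begin{proposition}\label{prop:cover}
If $F$ is contracted, then $\cM_F=\cM_F^\circ\cup\bigcup_G\cM_G$, where $G$ runs over the results of all moves on $F$.
\end{proposition}

\begin{proof}
We first show that for any forest, $\Pi_F$ is the set of all amalgamations of tuples; compare \cite{PSW}. One inclusion follows by continuity. For the other, let $C$ be a limit of amalgamations of totally positive tuples. Choose $I$ with $\Delta_I(C)\ne0$, and direct the edges in $I_v$ towards $v$. Each $D_v$ is the graph of a matrix $m_v(f,e)$ from incoming to outgoing edges. The coordinates of the amalgamation in the chart $\Delta_I\ne0$ are, up to sign, the products of these entries along directed paths between legs.

Every internal edge $e$ is reached by a directed path from a leg. Rescale its coordinate by a positive number so that the largest absolute weight of such a path is $1$. Then each $|m_v(f,e)|$ is the absolute weight of a path from a leg to $e$. It is therefore at most $1$ if $e$ is internal, and bounded if $e$ is a leg. A subsequence converges to a tuple $D$ with $\gl(D)=C$.

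A tuple on $G$ gives a tuple on $F$ with the same amalgamation. For (S), amalgamate the two new vertices. For (D), add the deleted edge as a loop at its white end and as a coloop at its black end. Thus $\Pi_G\subset\Pi_F$. It remains to show that $C=\gl(D)$ lies in some $\Pi_G$ if $D$ is not strict.

\medskip\noindent\emph{Case 1: $\kappa_{D_v}(J)\le1$ for a channel $J$ at a grey vertex of type $(h,d)$.}
We claim that $D_v$ is an amalgamation on a tree with two vertices carrying $J$ and $J^c$. Suppose that $\kappa=1$. After a shift, $D_v$ is the row span of
\[
\begin{pmatrix}A&0\\a&b\\0&B\end{pmatrix},\quad\text{the $2$-sum of}\quad\begin{pmatrix}A&0\\a&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&b\\0&B\end{pmatrix},
\]
where $a,b$ are single rows. By \eqref{eq:glue}, the minors of either factor that contain the new column have a common sign, and so do those that avoid it. After changing the sign of that column in both factors if necessary, both are non-negative.

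Suppose that $\kappa=0$. Then $D_v$ is a direct sum, and we add a loop to one summand and a coloop to the other. The helicities are $(\rk J,\rk J^c+1)$ or $(\rk J+1,\rk J^c)$. The first choice is allowed unless $\rk J=0$ or $\rk J^c=|J^c|$. As $0<h<d$, the second is allowed in those cases. This proves the claim.

If both vertices are grey or trivalent, we have found a splitting. Otherwise, by parity, one of them is white of degree at least four. The other then has helicity $h$ and degree at most $d-2$, so $h\le d-3$. Expand the white vertex into two white vertices, the first trivalent and carrying two consecutive edges of $v$. Amalgamate the second with the remaining vertex. The result has the grey type $(h,d-1)$, so again we have found a splitting.

\medskip\noindent\emph{Case 2: there is no such channel.}
Then the $D_v$ at grey vertices have no loops or coloops. By parity we may assume that $D_v$ has a loop $e$ for a white vertex $v$. If $e$ is a leg, detach it. If $e=vw$ is internal, then \eqref{eq:glue} involves only the minors of $D_w$ containing $e$. We may therefore set the other minors to zero, which makes $e$ a coloop of $D_w$. If $w$ is black, delete $e$. If $w$ is grey, we are in Case 1.
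\end{proof}

\begin{lemma}\label{lem:separate}
Let $F,F'$ be contracted forests of the same shape. Let $G$ and $G'$ denote results of moves on $F$ and $F'$, respectively.
\begin{enumerate}
\item $\cM_F^\circ$ is disjoint from every $P_{G'}$. It is disjoint from $\cM_{F'}$ unless $F=F'$.
\item If $\cM_G^\circ$ meets $P_{G'}$, then the two moves agree up to the helicities of grey vertices. If $\cM_G^\circ$ meets $\cM_{G'}$, then $F=F'$ and the two moves agree.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (1). On $P_{G'}$ either the momentum $p_e$ of the deleted edge or the variable $s^v_J$ of the split channel vanishes. By Lemma \ref{lem:strict} neither vanishes anywhere on $\cM_F^\circ$. So by Proposition \ref{prop:cover}, a point of $\cM_F^\circ\cap\cM_{F'}$ lies in $\cM_{F'}^\circ$. Its two induced configurations differ by real rescalings.

Consider a grey vertex of degree $d$, with helicities $h$ in $F$ and $h'$ in $F'$. The sum of the counterclockwise angles between the consecutive lines $\R\la_e^v$ is unchanged by rescalings. It equals $(h-1)\pi$ or $(d-h+1)\pi$, depending on the basis. For $\tl^v$ it equals $(h+1)\pi$ or $(d-h-1)\pi$. The same holds with $h'$ in place of $h$. If $h\ne h'$, this gives both $h+h'=d+2$ and $h+h'=d-2$, which is impossible.

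\medskip

For (2), let $y\in\cM_G^\circ\cap P_{G'}$. Suppose that $G'$ deletes $e$ and $G$ does not. Then $p_e(y)=0$, which contradicts Lemma \ref{lem:strict} unless $e$ ends in a lollipop of $G$. That happens only if $G$ detaches the other leg of a bivalent vertex. In that case $e$ is a coloop, so $\la_e\neq0$ by Lemma \ref{lem:winding}(1), whereas $\la_e=0$ on $P_{G'}$.

Now suppose that $G'$ splits $v$ along $J$. Then $s^v_J(y)=0$, so by Lemma \ref{lem:strict} the move to $G$ also splits $v$. Let $v_1,v_2$ be its new vertices, carrying $I$ and $I^c$ and joined by $e$. Let $D_1,D_2$ be their spaces in a strict tuple over $y$. By \eqref{eq:kappa} and Lemma \ref{lem:mandelstam}, $J$ has connectivity at most one in $D_1\oplus_2D_2$.

If $J$ or $J^c$ were properly contained in $I$ or $I^c$, it would be a channel at a grey vertex of $G$, contradicting strictness. Suppose that $I$ and $J$ cross. If $v_1$ and $v_2$ are both trivalent, then $D_1\oplus_2D_2\in\Gr_{\ge0}(2,4)$ has a single vanishing minor, indexed by $I$ or $I^c$, and $J$ has connectivity two. So assume that $v_1$ is grey. The matroid of $D_2$ is connected: otherwise some proper cyclic interval would have connectivity zero, since the components of a positroid form a non-crossing partition \cite{ARW}. Hence for each $i\in I^c$, the matroid of $D_1$ with $e$ renamed $i$ is a minor of the $2$-sum. Connectivity does not increase under taking minors; see \cite[Sections 7.1 and 8.2]{Oxley} for both facts. Taking $i\notin J$ and $i\in J$, we find that $J\cap I$ and $(J\cap I)\cup\{e\}$ both have connectivity at most one in $D_1$. One of them is a channel at $v_1$, a contradiction.

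So $\{I,I^c\}=\{J,J^c\}$. Suppose a new trivalent vertex is white in $G$ and black in $G'$. Its spinors $\tl$ are pairwise independent at $y$ by Lemma \ref{lem:strict}, but on $P_{G'}$ its momenta have proportional rows. This is impossible, and so is the opposite case by parity. This proves the first claim of (2). The second follows by applying (1) to the contractions of $G$ and $G'$, since the helicities of $G$ determine those of $F$.
\end{proof}

It remains to show that $\cM_F$ lies on one side of each $\cM_G$. For this we need a suitable local equation.

\begin{lemma}\label{lem:equation}
Let $G$ be the result of a move on a contracted forest $F$. Then $K_G$ is a prime divisor in $K_F$. There is a real rational function $\varphi$ on $K_F$, semi-invariant under $\GL_2\times\GL_2$, which vanishes to order one along $K_G$ and is regular and non-zero on $\cM_F^\circ$.
\end{lemma}

\begin{proof}
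Theorem \ref{thm:rational}(1) gives $\dim K_G=\dim K_F-1$ for each move. It therefore suffices to give $\varphi$, together with a curve in $K_F$ through a general point of $K_G$ along which $\varphi$ has a simple zero. We will deform a configuration at one or two vertices. A small deformation of non-zero spinors $(\la_f,\tl_f)$ extends over the subtree beyond $f$: apply a suitable curve in $\GL_2\times\GL_2$ to that subtree.

\medskip\noindent\emph{Splitting $v$ along $J$.}
Take $\varphi=s^v_J$. Let $v_1$ carry $J$, let $v_2$ carry $J^c$, and let $e$ join them. They are not both white and not both black. Since $s^v_J=s^v_{J^c}$, we may assume that $v_1$ is not black and $v_2$ is not white. By Lemma \ref{lem:strict} there are $f\in J$ and $f'\in J^c$ with $[ef]\ne0$ and $\langle ef'\rangle\ne0$ for a general configuration on $G$. Deform it by
\[
\la^v_f\mapsto\la^v_f+t\la^v_{f'},\qquad\tl^v_{f'}\mapsto\tl^v_{f'}-t\tl^v_f.
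\]
This preserves the equations at $v$, and it gives $s^v_J=\pm t\langle ef'\rangle[ef]$.

\medskip\noindent\emph{Deleting $e$.}
Let $v$ be a white end of $e$. We construct a rational vector $\mu$ spanning the common line of the spinors $\la^v_f$. Choose a path from a leg $j$ to $v$ which avoids $e$, and start with $\mu_j=\la_j$. At a white vertex of the path keep the vector. At any other vertex move around through consecutive edges $f,f'$, letting $\mu_{f'}$ be the vector in the column space of $p_{f'}$ with $\det(\mu_f,\mu_{f'})=1$. The final vector $\mu$ is covariant under $\GL_2$ up to a power of the determinant. It is regular and non-zero on $\cM_F^\circ$ and on $\cM_G^\circ$, by Lemmas \ref{lem:strict} and \ref{lem:winding}(1). For a black end of $e$ define $\tilde\mu$ by parity.

Define $\varphi$ by $p_e=\varphi\,\mu\tilde\mu^T$ if $e$ is internal. If $e$ is a leg, define it by $\la_e=\varphi\mu$ at a white vertex and by $\tl_e=\varphi\tilde\mu$ at a black vertex. Take a general configuration on $G$. Restore $e$ with $p_e=t\mu\tilde\mu^T$, with $\la_e=t\mu$, or with $\tl_e=t\tilde\mu$, respectively. At a white end, the equation $\la^v(\tl^v)^T=0$ is restored by changing one other spinor $\tl^v_f$ linearly in $t$. At a black end, change one other spinor $\la_f$. For small $t\ne0$ we obtain a regular configuration on $F$, and $\varphi=t+O(t^2)$.
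\end{proof}

\begin{proposition}\label{prop:facet}
Let $F$ be contracted. For each move, $V_G$ is a prime divisor in $V_F$, and near a general point of $\cM_G^\circ$ the set $\cM_F$ is a half-space bounded by $\cM_G^\circ$. If $\cM_F^\circ$ is oriented, then the $\cM_G^\circ$ can be oriented so that $\partial[\cM_F]=\sum_G[\cM_G]$.
\end{proposition}

\begin{proof}
The first claim follows from Proposition \ref{prop:open}, Lemma \ref{lem:equation} and (G2). As $P_F$ is normal, there is a proper closed subset of $P_G$ outside of which $P_F$ and $P_G$ are smooth and $\varphi$ is a local equation of $P_G$. These are the subvarieties referred to in (G2). So at a general point $y\in\cM_G^\circ$, the variety $V_F$ is smooth and $\varphi$ is a coordinate function defining $V_G$.

By Lemma \ref{lem:separate}(2), $y$ lies in no $\cM_{G'}$ for another move. By Propositions \ref{prop:open} and \ref{prop:cover}, $\cM_F$ is therefore open and closed in the complement of $V_G$ near $y$. It contains at least one side, since $\cM_F^\circ$ is dense in it. It contains only one, since $\varphi$ has constant sign on the connected set $\cM_F^\circ$.

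The cycle $\partial[\cM_F]$ is supported on $\bigcup_G\cM_G$. Each $\cM_G^\circ$ is a connected manifold, and it is open in this union by Lemma \ref{lem:separate}(2). The cycle restricts to a top-dimensional Borel--Moore cycle on $\cM_G^\circ$ of multiplicity $\pm1$, that is, to an orientation.
\end{proof}

\section{The momentum amplituhedron is a positive geometry}\label{sec:last}

We now assemble the faces into a boundary system. Let $F_0$ be the forest with one vertex, of type $(k,n)$. Then $\cM_{F_0}=\cM$ and $V_{F_0}=X$. Call a contracted forest a \emph{face} if it is obtained from $F_0$ by moves and contractions. We saw in Section \ref{sec:prelim} that $\cM_{F_0}^\circ$ is orientable. By Proposition \ref{prop:facet}, so is $\cM_F^\circ$ for every face $F$.

\begin{proposition}\label{prop:system}
Let $\cS$ be the set of pairs $(V,\bigcup_{F\in\cF}\cM_F)$, where $\cF$ is a non-empty set of faces of the same shape with $V_F=V$, and where each $\cM_F^\circ$ carries either orientation. Then $\cS$ is a boundary system.
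\end{proposition}

\begin{proof}
Let $T=\bigcup_{F\in\cF}\cM_F$, and let $G$ run over the results of all moves on members of $\cF$. The sets $\cM_F^\circ$ are open and smooth by Proposition \ref{prop:open}, and disjoint by Lemma \ref{lem:separate}. By that lemma and Proposition \ref{prop:cover}, a point of $\cM_G^\circ$ lies in only one of the sets $\cM_F$. So $T$ is a half-space near a general point of $\cM_G^\circ$, by Proposition \ref{prop:facet}. Such points are dense in $\cM_G$. It follows that
\[
\operatorname{int}T=\bigsqcup_{F\in\cF}\cM_F^\circ,\qquad\partial T=\bigcup_G\cM_G,\qquad\partial[T]=\sum_G[\cM_G].
\]
In particular $T$ is a region, and the components of its algebraic boundary are the prime divisors $V_G$.

Fix such a divisor $W$, and let $T'$ be the union of the $\cM_G$ with $V_G=W$. By Lemma \ref{lem:separate}(2), the contractions of these forests have the same shape and are pairwise distinct. So $(W,T')\in\cS$. We claim that $T'=T_W$. Each $\cM_G^\circ\subset T'$ is open in $W(\R)$, so $T'\subset T_W$. The set $(W\cap\partial T)\setminus T'$ lies in the other divisors, and so has dimension less than $\dim W$. By (G3) it contains no non-empty open subset of $W(\R)$. This proves the claim, and hence $\partial[T]=\sum_W[T_W]$.

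Finally, let $\dim V>0$ and $F\in\cF$. Then $F$ does not consist of lollipops only. If $F$ has a grey vertex of type $(h,d)$, we can split off a white trivalent vertex when $h\le d-3$ or $d=4$, and a black one otherwise. If $F$ has no grey vertex, we can detach a leg. So the algebraic boundary of $T$ is non-empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:system}, the pair $(X,\cM)$ belongs to a boundary system. All varieties in this system are unirational and have rational singularities by Proposition \ref{prop:open}. By Theorem \ref{thm:A}, $(X,\cM)$ is a positive geometry, and so is $(V_F,\cM_F)$ for every face $F$. The only moves on $F_0$ are splittings, so every pole of the canonical form lies in a divisor $\{s_I=0\}$.
\end{proof}

\begin{remark}
Proposition \ref{prop:tiling} computes the canonical form from any tiling of $\cM$ by positroid cells on which $\Phi$ is injective and birational. The BCFW tilings of \cite[Theorem A]{Gal} are of this kind, because the coordinates of a BCFW cell are rational functions of generic kinematics \cite{Book}. So the canonical form is the BCFW sum proposed in \cite{DFLP}, with each tile oriented as a subset of $\cM$. In particular, the spurious poles of this sum cancel.
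\end{remark}

\begin{remark}
Genericity enters through (G1)--(G3). Our proof does not decide whether $\cM$ is a positive geometry for the exceptional data at which one of these conditions fails.
\end{remark}

\end{document}
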